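\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ARC}{\dim_{\mathrm{ARC}}}

\begin{document}

\title{Dimension drop of $p$-energy measures on metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p>1$. Consider an Ahlfors regular space with the chain condition, and a $p$-energy satisfying the Poincar\'e inequality and the cutoff Sobolev inequality with $p$-walk dimension larger than $p$. We prove that all the $p$-energy measures are carried by one set whose packing dimension is strictly smaller than the dimension of the space. No self-similarity is assumed. On approximately self-similar spaces we show, without the chain condition, that singularity of the energy measures always implies such a drop. The underlying estimate also shows that the critical Korevaar--Schoen exponent decreases at a definite rate at $p$, and that Kigami's inequalities between the conformal dimension and the spectral dimension are strict. On manifolds with sub-Gaussian heat kernel estimates, it shows that the gradient of the heat semigroup decays in $L^q$ faster than $t^{-1/2}$ by a power when $q<2$, and more slowly by a power when $q>2$.
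\end{abstract}

\section{Introduction}

Brownian motion on the Sierpi\'nski gasket, the Sierpi\'nski carpet and many other fractals is slower than Euclidean Brownian motion \cite{BP88,BB99}. Its heat kernel is bounded above and below, with different constants, by
\begin{equation*}\label{HK}\tag*{$\mathrm{HK}(\beta)$}
\frac{C}{V(x,t^{1/\beta})}\exp\Bigl(-c\Bigl(\frac{d(x,y)^\beta}{t}\Bigr)^{\frac1{\beta-1}}\Bigr),
\end{equation*}
where the walk dimension $\beta$ exceeds $2$. The energy measures of such a diffusion, which replace $|\nabla f|^2\dd x$, are singular with respect to the volume. Kusuoka \cite{Kus89} discovered this on the gasket, and it was extended to other self-similar sets in \cite{BST99,Hin05,HN06}. Kajino and Murugan \cite{KM20} derived it from volume doubling and \ref{HK} with $\beta>2$.

For other exponents $p>1$ there are now $p$-energies on many fractals \cite{Kig23,MS25,Mur26}, each with a $p$-walk dimension $\beta_p$. Murugan and Shimizu \cite[Problem 10.5]{MS25} asked about the singularity of the $p$-energy measures. Yang \cite{Yan25} proved it when $\beta_p>p$, under volume doubling, the chain condition, the Poincar\'e inequality and the cutoff Sobolev inequality. Eriksson-Bique \cite{Eri26} then showed that a capacity upper bound can replace the last hypothesis.

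These theorems place the energy on a null set, but give no information on its size. For harmonic measure, the corresponding step from singularity to a loss of dimension is a classical theme \cite{Bou87,Zdu90,Azz20}. Here it leads to the following question.

\medskip
\noindent\textbf{Question:} Does $\beta_p>p$ force the $p$-energy measures onto a set of smaller dimension than the space?
\medskip

In some examples the answer can be read off from an exact description of the measures. On the gasket, for $p=2$, they are given by products of matrices \cite{Kus89}. On the Vicsek set they live on countably many segments \cite{BC23}. We know of no earlier result for general spaces, even when $p=2$.

We answer the question affirmatively, for all $p>1$. On approximately self-similar spaces we also prove a dichotomy: either the dimension drops, or some energy measure has a non-zero absolutely continuous part. The proofs rest on a scale-invariant estimate for fractional moments of the energy, Proposition \ref{prop_key}. This estimate has consequences that do not mention energy measures. They concern Korevaar--Schoen spaces with exponents $q\ne p$, the conformal dimension, and the gradient of the heat kernel on manifolds.

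Two ideas come from earlier work. In \cite{KM20,Yan25}, a chaining argument contradicts the reverse Poincar\'e inequality at a Lebesgue point of the density of a harmonic function's energy. We run that argument at a single scale, and find a definite non-uniformity of the energy inside a dyadic cube. We then accumulate these gains through sums of square roots, as Bourgain \cite{Bou87} did for harmonic measure. We work with nonlinear resolvents in place of harmonic functions. They span a dense subspace of the domain, and they let us apply one estimate both to the gradient, for $q<p$, and to the flux, for $q>p$.

We fix $p\in(1,\infty)$ and write $p'=p/(p-1)$. We write $a\lesssim b$ if $a\le Cb$ for a positive constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants may change from line to line.

\section{Statement of main results}\label{sec_main}

Let $(X,d)$ be a complete separable metric space with at least two points and relatively compact balls. Let $m$ be a Radon measure with full support. Write $B(x,r)$ for the open ball, $V(x,r)=m(B(x,r))$, and $f_A$ for the $m$-average of $f$ over $A$. Let $\Psi$ be a homeomorphism of $[0,\infty)$ with $\Psi(2r)\le C_\Psi\Psi(r)$.

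We use the notion of a $p$-energy $(\E,\F)$ from \cite[Section 2]{Yan25}. Thus $\F$ is a dense subspace of $L^p(X;m)$ and $\E^{1/p}$ is a seminorm on $\F$. The functional $\E$ is closed, Markovian, regular and strongly local, and it satisfies the $p$-Clarkson inequality. For bounded $f,g\in\F$ we have $fg\in\F$ and
\begin{equation}\label{alg}
\E(fg)^{1/p}\le\|f\|_\infty\E(g)^{1/p}+\|g\|_\infty\E(f)^{1/p}.
\end{equation}
For $p=2$, every strongly local regular Dirichlet form is an example. The derivative $\E(f;g)=\frac1p\frac{\mathrm d}{\mathrm dt}\E(f+tg)|_{t=0}$ exists and is linear in $g$, and $\E(f;f)=\E(f)$.

Let $\Gamma(f)$ be the canonical $p$-energy measure of $f\in\F$, constructed in \cite{Sas26}. It has total mass $\E(f)$ and obeys the chain and Leibniz rules. For each Borel set $A$, the map $f\mapsto\Gamma(f)(A)^{1/p}$ is a seminorm. If $f-g$ is constant on an open set, then $\Gamma(f)=\Gamma(g)$ there.

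We consider the following conditions.
\begin{itemize}[leftmargin=1.6cm]
\item[VD] $V(x,2r)\lesssim V(x,r)$ for all $x\in X$ and $r>0$.
\item[V$(d_h)$] $V(x,r)\asymp r^{d_h}$ for all $x\in X$ and $0<r<\diam(X)$.
\item[CC] There is $C_{cc}\ge1$ such that, for every $N\ge1$, any $x,y\in X$ are joined by a chain $x=x_0,\dots,x_N=y$ with $d(x_{i-1},x_i)\le C_{cc}d(x,y)/N$.
\item[PI$(\Psi)$] There is $A_{PI}\ge1$ such that for all $f\in\F$ and all balls $B=B(x,r)$ with $r<\diam(X)/A_{PI}$,
\[\int_B|f-f_B|^p\dd m\lesssim\Psi(r)\,\Gamma(f)(B(x,A_{PI}r)).\]
\item[CS$(\Psi)$] There is $A_S>1$ such that for every ball $B(x,r)$, with $B'=B(x,A_Sr)$, there is a cutoff function $\phi$ for $B(x,r)\subseteq B'$ satisfying
\[\int_{B'}|f|^p\dd\Gamma(\phi)\lesssim\Gamma(f)(B')+\frac1{\Psi(r)}\int_{B'}|f|^p\dd m\quad\text{for all }f\in\F.\]
\end{itemize}
A cutoff function for $U\subseteq U'$ is a function $\phi\in\F$ with $0\le\phi\le1$ that equals $1$ near $\overline U$ and has support in $U'$. In integrals against energy measures we always use quasi-continuous versions. When $\Psi(r)=r^{\beta_p}$ we write PI$(\beta_p)$ and CS$(\beta_p)$.

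We assume CC only when we say so. The following condition expresses what we need from CC and $\beta_p>p$ together. Given $A_c\ge1$, $\eta\in(0,1)$ and $\lambda>1$, call a scale $r>0$ \emph{$(\eta,\lambda)$-short} if for all $x\in X$ and $y\in B(x,r)$ there are $N\ge1$ and points $x=x_0,\dots,x_N=y$ in $B(x,A_cr)$ with
\begin{equation}\label{short}
d(x_{i-1},x_i)\le r/\lambda\quad(1\le i\le N),\qquad N^p\,\Psi(r/\lambda)\le\eta\,\Psi(r).
\end{equation}
We say that the \emph{short chain condition} SC$(\Psi)$ holds if there is $A_c\ge1$ such that, for every $\eta\in(0,1)$, there is $\lambda>1$ for which all sufficiently small scales are $(\eta,\lambda)$-short. Under CC we may take $A_c=C_{cc}$ and $N=\lceil C_{cc}\lambda\rceil$. So SC$(\Psi)$ follows from CC and
\begin{equation}\label{Psi}
\liminf_{\lambda\to\infty}\,\limsup_{r\downarrow0}\frac{\lambda^p\Psi(r/\lambda)}{\Psi(r)}=0.
\end{equation}
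In particular, CC implies SC$(\beta_p)$ whenever $\beta_p>p$.

Our first main result is the dimension drop.

\begin{theorem}\label{thm_drop}
Assume \textup{VD}, \textup{PI}$(\Psi)$, \textup{CS}$(\Psi)$ and \textup{SC}$(\Psi)$. Then there are $\varepsilon\in(0,1)$ and compact sets $S_1,S_2,\dots$, with union $S$, such that the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For each $j$ there is $C_j$ with $m(\{x:d(x,S_j)<r\})\le C_jr^\varepsilon$ for $0<r<1$.
\item $\Gamma(f)(X\setminus S)=0$ for every $f\in\F$.
\item For every $f\in\F$ and $\Gamma(f)$-a.e.\ $x\in X$,
\[\liminf_{r\downarrow0}\;r^\varepsilon\,\frac{\Gamma(f)(B(x,r))}{V(x,r)}>0.\]
\end{enumerate}
In particular, assume \textup{V}$(d_h)$, \textup{CC}, \textup{PI}$(\beta_p)$ and \textup{CS}$(\beta_p)$ with $\beta_p>p$. Then all the $p$-energy measures are carried by one set $S$ whose Hausdorff and packing dimensions satisfy
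\[\dim_HS\le\dim_PS\le d_h-\varepsilon,\]
where $\varepsilon>0$ depends only on $p$, $d_h$, $\beta_p$ and the constants in the four conditions.
\end{theorem}

\begin{remark}
(1) Singularity is proved in \cite[Theorem 2.1]{Yan25} under the weaker form of \eqref{Psi} in which both limits are lower limits. For $\Psi(r)=r^{\beta_p}$ the hypotheses agree. We do not determine the best value of $\varepsilon$.

(2) Under VD and PI$(\beta_p)$, by \cite{Eri26}, the condition CS$(\beta_p)$ follows if each ball has a continuous cutoff function for $B(x,r)\subseteq B(x,2r)$ with energy at most $CV(x,r)/r^{\beta_p}$. Theorem \ref{thm_drop} therefore applies on the Sierpi\'nski carpet for all $p>1$, by \cite{MS25} and the inequality $\beta_p>p$ from \cite[Section 9]{KS24}. The Poincar\'e and capacity estimates for all generalized Sierpi\'nski carpets are in \cite{Mur26}.
\end{remark}

We call a compact space $X$ \emph{approximately self-similar} if there is $L\ge1$ with the following property. For every ball $B(x,r)$ with $r\le\diam(X)$ there is an $L$-bi-Lipschitz map $F:(B(x,r),d/r)\to(X,d)$ whose image contains $B(F(x),1/L)$. This is the notion of \cite{Kle06}, with the size of the image made explicit. On such spaces no hypothesis on chains is needed.

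\begin{theorem}\label{thm_dich}
Let $X$ be compact and approximately self-similar. Assume \textup{VD}, \textup{PI}$(\beta_p)$ and \textup{CS}$(\beta_p)$ for some $\beta_p>0$. Then exactly one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{SC}$(\beta_p)$ holds, and hence so do the conclusions of Theorem \ref{thm_drop}.
\item There are $f\in\F$ and a ball $B$ such that $\Gamma(f)(B)>0$ and $\Gamma(f)\le m$ on $B$.
\end{enumerate}
In particular, if all the $p$-energy measures are singular, then the dimension drops.
\end{theorem}

For compact $X$, $q\in[1,\infty)$ and $s>0$, let $B^s_q$ be the Korevaar--Schoen space of all $f\in L^q(X;m)$ such that
\[K_q(f,r):=\int_X\frac1{V(x,r)}\int_{B(x,r)}|f(x)-f(y)|^q\,m(\mathrm dy)\,m(\mathrm dx)=O(r^{sq})\quad\text{as }r\downarrow0.\]
The critical exponent $\alpha_q$ is the supremum of those $s$ for which $B^s_q$ contains a non-constant function, see \cite{Bau24}. It is non-increasing in $q$, and $\alpha_q\equiv1$ on a Euclidean cube. The Ahlfors regular conformal dimension $\ARC$ is the infimum of the dimensions of the Ahlfors regular metrics quasisymmetric to $d$.

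\begin{theorem}\label{thm_exp}
Let $X$ be compact and connected. Assume \textup{VD}, \textup{PI}$(\beta_p)$, \textup{CS}$(\beta_p)$ and \textup{SC}$(\beta_p)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is $\varepsilon>0$ such that
\[\alpha_q\ge\frac{\beta_p}p+\varepsilon\Bigl(\frac1q-\frac1p\Bigr)\quad\text{for }1\le q<p,\qquad
\alpha_q\le\frac{\beta_p}p-\varepsilon\Bigl(\frac1p-\frac1q\Bigr)\quad\text{for }q>p.\]
\item Assume also \textup{V}$(d_h)$, and let $d_{s,p}=pd_h/\beta_p$. Then
\[\ARC<d_{s,p}\quad\text{if }d_{s,p}<p,\qquad\qquad\ARC>d_{s,p}\quad\text{if }d_{s,p}>p.\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $p=2$, the number $d_{s,p}$ is the spectral dimension. The non-strict form of (2) is due to Kigami \cite[Section 4.7]{Kig20}, in the setting of weighted partitions. Equality holds on Euclidean cubes, where $\beta_p=p$. The inequality $\ARC<d_h$ for generalized Sierpi\'nski carpets appears in \cite{Che26}. Part (1) should be compared with \cite{Yan26}, which concerns the alternative between $\beta_q=q$ and $\beta_q>q$ when $q$-energies exist for an interval of exponents. We assume the existence of a single $p$-energy.
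\end{remark}

The last two results concern diffusions. The first uses our estimate at large scales. Let $X$ be a complete connected non-compact Riemannian manifold, or the cable system of an infinite connected graph of bounded degree. Let $\E(f)=\int|\nabla f|^2\dd m$, with heat semigroup $P_t$ and heat kernel $p_t$. Take $\Psi(r)=\max\{r^2,r^\beta\}$. Under VD, the conditions PI$(\Psi)$ and CS$(\Psi)$ are together equivalent to two-sided heat kernel bounds that are Gaussian at small scales and sub-Gaussian at large scales \cite{BBK06,GHL15}.

\begin{theorem}\label{thm_grad}
In this setting, assume \textup{VD}, \textup{PI}$(\Psi)$ and \textup{CS}$(\Psi)$ with $\beta>2$. Then there is $\varepsilon>0$ such that for all $t\ge1$,
\begin{equation}\label{L1}
\sup_{y\in X}\int_X|\nabla_xp_t(x,y)|\,m(\mathrm dx)\lesssim t^{-\frac12-\varepsilon}.
\end{equation}
Moreover, for $t\ge1$,
\[\|\nabla P_t\|_{q\to q}\lesssim t^{-\frac12-\varepsilon(\frac2q-1)}\quad(1\le q\le2),\qquad
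\|\nabla P_t\|_{q\to q}\gtrsim t^{-\frac12+\varepsilon(1-\frac2q)}\quad(2\le q\le\infty).\]
\end{theorem}

The rate $t^{-1/2}$ holds for $1<q\le2$ on every complete manifold \cite{CD03}. It underlies the boundedness of the Riesz transform for these $q$ under sub-Gaussian upper bounds \cite{CCFR17}. Feneuil \cite{Fen25} showed that slow diffusion makes the Riesz transform unbounded for $q>2$. Under two-sided bounds, Theorem \ref{thm_grad} gives a power of $t$ on both sides of $q=2$.

\begin{corollary}\label{cor_time}
Let $p=2$. Assume \textup{V}$(d_h)$, \textup{CC}, \textup{PI}$(\beta)$ and \textup{CS}$(\beta)$ with $\beta>2$. Let $(Y_t)$ be the associated diffusion, and let $S,\varepsilon$ be as in Theorem \ref{thm_drop}. For $f\in\F$, let $M^{[f]}$ be the martingale part of $f(Y_t)$. Then, for quasi-every starting point, almost surely the measure $\mathrm d\langle M^{[f]}\rangle_t$ is carried by $\{t>0:Y_t\in S\}$, and this set has Hausdorff dimension at most $1-\varepsilon/\beta$.
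\end{corollary}

Section \ref{sec_cacc} collects the tools. Section \ref{sec_drop} contains the key estimate and the proof of Theorem \ref{thm_drop}. Theorems \ref{thm_dich} and \ref{thm_exp} are proved in Sections \ref{sec_dich} and \ref{sec_exp}, and the results on diffusions in Section \ref{sec_diff}.

\section{Resolvents and Caccioppoli inequalities}\label{sec_cacc}

From now on we assume VD, PI$(\Psi)$ and CS$(\Psi)$. When $\Psi(r)=r^{\beta_p}$ we write $\beta=\beta_p$. The chain condition is a standing assumption in \cite{Yan25}, but it is not used in the proofs of the results that we quote from there.

By the Clarkson inequality, the norm $(\E(f)+\|f\|_p^p)^{1/p}$ is uniformly convex \cite[Section 3]{KS24}. So $\F$ is reflexive. The adjoint of the inclusion $\F\to L^p$ then has dense range, so $\F^*$ and $\F$ are separable.

Let $\D$ be the set of bounded $u\in\F$ for which there is a function $\mathcal Lu\in L^{p'}(X;m)$ with
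\[\E(u;v)=\int_Xv\,\mathcal Lu\dd m\quad\text{for all }v\in\F.\]

\begin{lemma}\label{lem_res}
Let $f\in L^p\cap L^\infty$ and $\kappa>0$. The functional $u\mapsto\E(u)+\kappa\|u-f\|_p^p$ has a unique minimizer $u=R_\kappa f$ in $\F$. It belongs to $\D$, and $\mathcal Lu=\kappa|f-u|^{p-2}(f-u)$. If $f\in\F$, then
\begin{equation}\label{res}
\E(R_\kappa f)+\kappa\|R_\kappa f-f\|_p^p\le\E(f),
\end{equation}
and $R_\kappa f\to f$ weakly in $\F$ as $\kappa\to\infty$.
\end{lemma}

\begin{proof}
The functional is continuous, strictly convex and coercive on a reflexive space, so it has a unique minimizer. Truncation at $\pm\|f\|_\infty$ increases neither term, so the minimizer is bounded. The formula for $\mathcal Lu$ is the Euler--Lagrange equation. Comparison with $f$ gives \eqref{res}. Hence $R_\kappa f$ is bounded in $\F$ for $\kappa\ge1$ and tends to $f$ in $L^p$, which gives weak convergence.
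\end{proof}

We use the self-improved cutoff Sobolev inequality \cite[Proposition 3.1]{Yan25}. For each $\delta>0$ there is $C_\delta$ such that every ball $B(x,r)$ has a cutoff function $\phi$ for $B(x,r)\subseteq B(x,2r)$ with
\begin{equation}\label{self}
\int_X|h|^p\dd\Gamma(\phi)\le\delta\int_{B(x,2r)}\phi^p\dd\Gamma(h)+\frac{C_\delta}{\Psi(r)}\int_{B(x,2r)}|h|^p\dd m\quad\text{for all }h\in\F.
\end{equation}
Taking $\delta=1$, and $h=1$ on $B(x,3r)$, we obtain a cutoff function with
\begin{equation}\label{cap}
\E(\phi)\lesssim V(x,r)/\Psi(r).
\end{equation}

The next lemma adds a right-hand side to the reverse Poincar\'e inequality of \cite[Lemma 3.3]{KM20} and \cite[Proposition 3.3]{Yan25}.

\begin{lemma}\label{lem_cacc}
For all $u\in\D$, $a\in\mathbb R$ and all balls $B(x,r)$,
\[\Gamma(u)(B(x,r))\lesssim\frac1{\Psi(r)}\int_{B(x,2r)}|u-a|^p\dd m+\Psi(r)^{p'-1}\int_{B(x,2r)}|\mathcal Lu|^{p'}\dd m.\]
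\end{lemma}

\begin{proof}
Let $h=u-a\chi$, where $\chi\in\F\cap C_c(X)$ equals $1$ on $B(x,3r)$. Let $\phi$ be as in \eqref{self}, and put $I=\int\phi^p\dd\Gamma(h)$. Then $\Gamma(u)(B(x,r))\le I$. As in the proof of \cite[Proposition 3.3]{Yan25}, the Leibniz rule, the chain rule and H\"older's inequality give
\[I\le\E(h;h\phi^p)+p\,I^{1/p'}\Bigl(\int|h|^p\dd\Gamma(\phi)\Bigr)^{1/p}.\]
By Young's inequality and \eqref{self}, with $\delta$ small depending on $p$, the last term is at most $\frac12I+C\Psi(r)^{-1}\int_{B(x,2r)}|u-a|^p\dd m$. By strong locality and Young's inequality,
\[\E(h;h\phi^p)=\int h\phi^p\,\mathcal Lu\dd m\le\int_{B(x,2r)}\Bigl(\frac{|u-a|^p}{\Psi(r)}+\Psi(r)^{p'-1}|\mathcal Lu|^{p'}\Bigr)\dd m.\]
The result follows.
\end{proof}

Let $\lambda\ge12$ and $r_n=\lambda^{-n}$ for $n\in\mathbb Z$. By \cite[Theorem 2.2]{HK12}, there are partitions $\Q_n$ of $X$ into Borel sets, called cubes, such that $\Q_{n+1}$ refines $\Q_n$. Each $Q\in\Q_n$ has a centre $x_Q$ with
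\begin{equation}\label{cube}
B(x_Q,r_n/3)\subseteq Q\subseteq B(x_Q,2r_n).
\end{equation}
The constants in \eqref{cube} do not depend on $\lambda$. The children of $Q\in\Q_n$ are the cubes of $\Q_{n+1}$ contained in $Q$.

\begin{lemma}\label{lem_int}
Let $X$ be compact and $n\in\mathbb Z$. Given real numbers $(a_Q)_{Q\in\Q_n}$, put
\[\omega_Q=\max\{|a_{Q'}-a_Q|:Q'\in\Q_n,\ d(x_Q,x_{Q'})\le6r_n\}.\]
There is $f\in\F$ with $\min a_Q\le f\le\max a_Q$ such that, for every $Q\in\Q_n$,
\[|f-a_Q|\le\omega_Q\ \text{ on }Q,\qquad\Gamma(f)(Q)\lesssim\frac{m(Q)}{\Psi(r_n)}\,\omega_Q^p.\]
\end{lemma}

\begin{proof}
Let $\phi_Q$ be a cutoff function for $B(x_Q,2r_n)\subseteq B(x_Q,4r_n)$ satisfying \eqref{cap}. Order $\Q_n$, and put $\psi_Q=\phi_Q\prod_{Q'<Q}(1-\phi_{Q'})$. Then $\psi_Q\ge0$ and $\sum\psi_Q=1$. Only boundedly many factors differ from $1$ on the support of $\phi_Q$. So \eqref{alg} and VD give $\E(\psi_Q)\lesssim m(Q)/\Psi(r_n)$.

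Let $f=\sum a_Q\psi_Q$. On $B(x_Q,2r_n)$ we have $f-a_Q=\sum(a_{Q'}-a_Q)\psi_{Q'}$, where the sum runs over the boundedly many $Q'$ in the definition of $\omega_Q$. Both estimates follow.
\end{proof}

\section{Proof of Theorem \ref{thm_drop}}\label{sec_drop}

Fix $A_c\ge1$. For $u\in\D$ and $P\in\Q_n$, write
\[\Lambda_u(P)=\Gamma(u)(P)+\Psi(r_n)^{p'-1}\int_P|\mathcal Lu|^{p'}\dd m.\]
All our results follow from the next estimate.

\begin{proposition}\label{prop_key}
There is $\eta\in(0,\frac12]$, depending only on $p$, $A_c$, $C_\Psi$ and the constants in \textup{VD}, \textup{PI}$(\Psi)$ and \textup{CS}$(\Psi)$, with the following property. Let $\lambda>1$, and let $n\le k$ be integers with $r_n\le\diam(X)$. Suppose that every scale in $[r_k,r_n]$ is $(\eta,\lambda)$-short. Then $\lambda\ge12$, and for all $u\in\D$, $P\in\Q_n$ and $t\in(0,1)$,
\begin{equation}\label{key}
\sum_{Q\in\Q_k,\ Q\subseteq P}\Gamma(u)(Q)^t\,m(Q)^{1-t}\le C\Bigl(\frac{r_k}{r_n}\Bigr)^{2\gamma\min\{t,1-t\}}\Lambda_u(P)^t\,m(P)^{1-t}.
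\end{equation}
The constants $C$ and $\gamma\in(0,1)$ depend only on $\lambda$ and on the same data as $\eta$.
\end{proposition}

\begin{proof}
If a scale $r$ is $(\eta,\lambda)$-short, then $\Psi(r/\lambda)\le\eta\Psi(r)$, and so $C_\Psi^{\lceil\log_2\lambda\rceil}\ge1/\eta$. By taking $\eta$ small we may therefore assume that $\lambda\ge\max\{12A_{PI},96A_c\}$. Write $\mu=\Gamma(u)$ and $\mathrm d\nu=|\mathcal Lu|^{p'}\dd m$.

\emph{Step 1. A cube with uniformly distributed energy has little energy.} Let $Q\in\Q_j$ with $n\le j<k$. Put $r=r_j$, $\rho=r_{j+1}$ and $\theta=\mu(Q)/m(Q)$. Suppose that
\begin{equation}\label{unif}
\tfrac12\theta\,m(Q')\le\mu(Q')\le2\theta\,m(Q')\quad\text{for every child }Q'\text{ of }Q.
\end{equation}
We claim that
\begin{equation}\label{little}
\mu(Q)\lesssim\Psi(r)^{p'-1}\nu(Q).
\end{equation}
In this step the implicit constants do not depend on $\eta$ or $\lambda$.

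Let $z\in B(x_Q,r/6)$ and $B_z=B(z,2\rho)$. The ball $B(z,2A_{PI}\rho)$ lies in $Q$. It is covered by children of $Q$ that are contained in $B(z,(2A_{PI}+4)\rho)$. By \eqref{unif} and VD, its $\mu$-measure is at most $C\theta\,m(B_z)$. So PI$(\Psi)$ gives
\begin{equation}\label{local}
\int_{B_z}|u-u_{B_z}|^p\dd m\lesssim\theta\,\Psi(\rho)\,m(B_z).
\end{equation}
If $z,z'\in B(x_Q,r/6)$ and $d(z,z')\le\rho$, then $B_z\cap B_{z'}$ contains $B(z,\rho)$. Hence
\[|u_{B_z}-u_{B_{z'}}|^p\lesssim\theta\,\Psi(\rho).\]

Put $s=r/(6A_c)$ and $a=u_{B_{x_Q}}$. The scale $s$ lies in $[\rho,r]$, so it is short. Thus each $y\in B(x_Q,s)$ is joined to $x_Q$ by a chain in $B(x_Q,r/6)$ with $N$ steps of size at most $\rho$, where
\[N^p\Psi(\rho)\lesssim N^p\Psi(s/\lambda)\le\eta\Psi(s)\le\eta\Psi(r).\]
Summing along the chain and using \eqref{local}, we get
\[\int_{B_y}|u-a|^p\dd m\lesssim N^p\theta\,\Psi(\rho)\,m(B_y)\lesssim\eta\,\theta\,\Psi(r)\,m(B_y).\]
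Let $y$ run over a maximal $\rho$-separated subset of $B(x_Q,s)$. The balls $B_y$ cover $B(x_Q,s)$, lie in $Q$ and have bounded overlap. Therefore
\begin{equation}\label{osc}
\int_{B(x_Q,s)}|u-a|^p\dd m\lesssim\eta\,\Psi(r)\,\mu(Q).
\end{equation}

On the other hand, $4\rho\le s/4$. So the children meeting $B(x_Q,s/4)$ lie in $B(x_Q,s/2)$. By \eqref{unif} and VD,
\[\mu(B(x_Q,s/2))\ge\tfrac12\theta\,V(x_Q,s/4)\gtrsim\mu(Q).\]
Apply Lemma \ref{lem_cacc} to $B(x_Q,s/2)$ and use \eqref{osc}. This gives
\[\mu(Q)\le C_1\eta\,\mu(Q)+C_1\Psi(r)^{p'-1}\nu(Q).\]
We now fix $\eta\le1/(2C_1)$, and \eqref{little} follows.

\emph{Step 2. The gain in one generation.} From here on, constants may depend on $\lambda$. By VD there is $b>0$ such that $m(Q')\ge b\,m(Q)$ for every child $Q'$ of $Q$. Suppose that \eqref{unif} fails. Then $\mu(Q)>0$, and the two probability vectors
\[a_{Q'}=\mu(Q')/\mu(Q),\qquad b_{Q'}=m(Q')/m(Q)\]
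differ by a factor larger than $2$ in some coordinate. Hence
\[1-\sum_{Q'}\sqrt{a_{Q'}b_{Q'}}=\frac12\sum_{Q'}\bigl(\sqrt{a_{Q'}}-\sqrt{b_{Q'}}\bigr)^2\ge\frac b2\Bigl(1-\frac1{\sqrt2}\Bigr)^2\ge\frac b{24}.\]
Choose $\delta\in(0,b/24]$ with $1-\delta>2^{-(p'-1)/2}$. If \eqref{unif} holds, we use the Cauchy--Schwarz inequality and \eqref{little} instead. In both cases,
\begin{equation}\label{step}
\sum_{Q'}\sqrt{\mu(Q')m(Q')}\le(1-\delta)\sqrt{\mu(Q)m(Q)}+C\sqrt{\Psi(r_j)^{p'-1}\nu(Q)m(Q)}.
\end{equation}

\emph{Step 3. Iteration.} Let $H_j$ be the sum of $\sqrt{\mu(Q)m(Q)}$ over the cubes $Q\in\Q_j$ contained in $P$. Let $T=\sqrt{\Lambda_u(P)m(P)}$, so that $H_n\le T$. Since $\eta\le\frac12$, we have $\Psi(r_j)\le2^{n-j}\Psi(r_n)$ for $n\le j\le k$. Summing \eqref{step} and using the Cauchy--Schwarz inequality on the last term, we obtain
\[H_{j+1}\le(1-\delta)H_j+C\,2^{-(j-n)(p'-1)/2}\,T.\]
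By the choice of $\delta$, this gives $H_k\lesssim(1-\delta)^{k-n}T$. That is \eqref{key} for $t=\frac12$, with $\lambda^{-\gamma}=1-\delta$. By H\"older's inequality, the left side of \eqref{key} is at most $H_k^{2t}m(P)^{1-2t}$ for $t\le\frac12$, and at most $H_k^{2(1-t)}\mu(P)^{2t-1}$ for $t\ge\frac12$. This proves the general case.
\end{proof}

Under SC$(\Psi)$, we fix $\lambda$ and $n_0$ such that $r_{n_0}\le\diam(X)$ and all scales $r\le r_{n_0}$ are $(\eta,\lambda)$-short. Then \eqref{key} holds whenever $n_0\le n\le k$.

\begin{proof}[Proof of Theorem \ref{thm_drop}]
We take $\varepsilon=\gamma$. Let $Q_k(x)$ be the cube of $\Q_k$ containing $x$.

First let $u\in\D$ and $P\in\Q_{n_0}$. Call $Q\in\Q_k$ \emph{heavy} if $\Gamma(u)(Q)>r_k^{-\gamma}m(Q)$. By \eqref{key} with $t=\frac12$, the cubes of $\Q_k$ in $P$ that are not heavy have total $\Gamma(u)$-measure at most
\[r_k^{-\gamma/2}\sum_{Q\in\Q_k,\ Q\subseteq P}\sqrt{\Gamma(u)(Q)m(Q)}\le C(u,P)\,r_k^{\gamma/2}.\]
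This is summable in $k$. By the Borel--Cantelli lemma, $\Gamma(u)|_P$ is carried by the union over $j\ge n_0$ of the sets
\[A(u,P,j)=\{x\in P:Q_k(x)\text{ is heavy for all }k\ge j\}.\]
The heavy cubes of $\Q_k$ have total $m$-measure at most $r_k^\gamma\E(u)$. For $k\ge j$, the $r_k$-neighbourhood of $A(u,P,j)$ is covered by the balls $B(x_Q,3r_k)$ with $Q\in\Q_k$ heavy. By VD, the closure of $A(u,P,j)$ is therefore a compact set with property (1).

Next choose a sequence $(f_i)$ in $\F\cap C_c(X)$ that is dense in $\F$. Enumerate the functions $R_\kappa f_i$, with $\kappa,i\in\mathbb N$, as $(u_l)$. By Lemma \ref{lem_res}, their closed linear span is $\F$. Let
\[\sigma=\sum_l2^{-l}\frac{\Gamma(u_l)}{1+\E(u_l)}.\]
If $\sigma(A)=0$, then the continuous seminorm $\Gamma(\cdot)(A)^{1/p}$ vanishes at each $u_l$, and hence on $\F$. Thus $\Gamma(f)\ll\sigma$ for all $f\in\F$. Let the $S_j$ enumerate the closures of the countably many non-empty sets $A(u_l,P,i)$. Then (1) and (2) hold.

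For $\sigma$-a.e.\ $x$, we have shown that
\[\liminf_{k\to\infty}\,r_k^\gamma\,\frac{\sigma(Q_k(x))}{m(Q_k(x))}>0.\]
The cubes generate the Borel $\sigma$-algebra. By martingale convergence, the ratio of $\Gamma(f)(Q_k(x))$ to $\sigma(Q_k(x))$ tends $\sigma$-a.e.\ to $\frac{\mathrm d\Gamma(f)}{\mathrm d\sigma}(x)$, which is positive $\Gamma(f)$-a.e. Since $Q_k(x)\subseteq B(x,4r_k)$ and $m(Q_k(x))\asymp V(x,r_k)$, we obtain (3).

Finally, under V$(d_h)$, property (1) says that $S_j$ has upper box dimension at most $d_h-\gamma$. Hence $\dim_PS\le d_h-\gamma$. Under CC with $\Psi(r)=r^\beta$, it suffices to choose $\lambda$ with $(2C_{cc})^p\lambda^{p-\beta}\le\eta$. This gives the stated dependence of $\varepsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm_dich}}\label{sec_dich}

The set $S$ in Theorem \ref{thm_drop} is $m$-null, so (a) and (b) exclude each other. Suppose that SC$(\beta)$ fails. We shall obtain the function in (b) as a limit of rescaled chain distances.

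Choose $A\ge1$ so large that $4A_{PI}L/A<\min\{1/(4L),\diam(X)\}$, and take $A_c=A$. There is $\eta\in(0,1)$ such that, for every $\lambda>1$, some scale $r\le\diam(X)/A$ is not $(\eta,\lambda)$-short. Put $N_\lambda=\eta^{1/p}\lambda^{\beta/p}$, and consider only $\lambda$ with $N_\lambda\ge1$. There are then $x\in X$ and $y\in B(x,r)$ such that every chain from $x$ to $y$ in $B(x,Ar)$ with steps at most $r/\lambda$ has more than $N_\lambda$ steps.

For $z\in B(x,Ar)$, let $n(z)\in[0,\infty]$ be the least number of steps in such a chain from $x$ to $z$. Let $F$ be the map provided by approximate self-similarity for $B(x,Ar)$. Define
\[x_\lambda=F(x),\qquad y_\lambda=F(y),\qquad g_\lambda=\min\{1,\,n\circ F^{-1}/N_\lambda\}\ \text{ on }B(x_\lambda,1/L).\]
Then $d(x_\lambda,y_\lambda)\le L/A$, $g_\lambda(x_\lambda)=0$ and $g_\lambda(y_\lambda)=1$. Moreover,
\begin{equation}\label{incr}
|g_\lambda(z)-g_\lambda(z')|\le1/N_\lambda\quad\text{whenever }d(z,z')\le1/(LA\lambda).
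\end{equation}
Pass to a sequence $\lambda\to\infty$ along which $x_\lambda\to x_*$ and $y_\lambda\to y_*$. Put $B_0=B(x_*,1/(2L))$ and $B=B(x_*,4A_{PI}L/A)$. Constants below may depend on $L$, $A$ and $\eta$, but not on $\lambda$.

In this proof we use cubes with ratio $12$. Let $\rho$ be the largest of their scales with $6\rho\le1/(LA\lambda)$, so that $\rho\asymp1/\lambda$. Apply Lemma \ref{lem_int} at this scale, with $a_Q=g_\lambda(x_Q)$ if $x_Q\in B(x_\lambda,1/L)$ and $a_Q=0$ otherwise. Call the resulting function $f_\lambda$. For large $\lambda$, \eqref{incr} gives $\omega_Q\le1/N_\lambda$ for every cube $Q$ meeting $B_0$. For these cubes,
\[\Gamma(f_\lambda)(Q)\lesssim m(Q)\rho^{-\beta}N_\lambda^{-p}\lesssim m(Q).\]
Consequently
\begin{equation}\label{bdd}
\Gamma(f_\lambda)(B(z,s))\lesssim V(z,s)\quad\text{if }B(z,s)\subseteq B_0\text{ and }s\ge\rho.
\end{equation}

We also have $|f_\lambda-g_\lambda(x_\lambda)|\le2/N_\lambda$ on $B(x_\lambda,\rho)$. By \eqref{bdd} and PI$(\beta)$, the averages of $f_\lambda$ over $B(x_\lambda,s)$ and $B(x_\lambda,2s)$ differ by at most $Cs^{\beta/p}$ when $\rho\le s\le L/A$. Fix $s\le L/A$ and sum over dyadic radii. One more application of PI$(\beta)$ compares $B(x_\lambda,s/2)$ with $B(x_*,s)$. For large $\lambda$ we get
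\[|(f_\lambda)_{B(x_*,s)}|\lesssim s^{\beta/p}+1/N_\lambda,\qquad|(f_\lambda)_{B(y_*,s)}-1|\lesssim s^{\beta/p}+1/N_\lambda,\]
the second estimate being proved in the same way. Fix $s$ so small that both left sides are at most $\frac14$ for all large $\lambda$.

Take $\chi\in\F\cap C_c(B_0)$ with $0\le\chi\le1$ and $\chi=1$ on $B$. By \cite[Lemma 6.1]{Yan25}, bounded $f,g\in\F$ satisfy
\[\E(fg)\le2^{p-1}\Bigl(\int|f|^p\dd\Gamma(g)+\int|g|^p\dd\Gamma(f)\Bigr).\]
So $\chi f_\lambda$ is bounded in $\F$, by \eqref{bdd}. Let $f$ be a weak limit along a subsequence.

The averages of $f$ over $B(x_*,s)$ and $B(y_*,s)$ differ by at least $\frac12$. Both balls lie in $B(x_*,2L/A)$, so PI$(\beta)$ gives $\Gamma(f)(B)>0$. Continuous seminorms are weakly lower semicontinuous. Hence \eqref{bdd} gives $\Gamma(f)(B')\lesssim m(B')$ for every ball $B'\subseteq B$. By the $5r$-covering lemma and VD, $\Gamma(f)\le Cm$ on $B$. A constant multiple of $f$ satisfies (b).\qed

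\section{Proof of Theorem \ref{thm_exp}}\label{sec_exp}

Since $X$ is compact, $\Q_{n_0}$ is finite. So \eqref{key} gives, for $u\in\D$, $t\in(0,1)$ and $k\ge n_0$,
\begin{equation}\label{global}
\sum_{Q\in\Q_k}\Gamma(u)(Q)^t\,m(Q)^{1-t}\le C(u)\,r_k^{2\gamma t(1-t)}.
\end{equation}
We prove part (1) with $\varepsilon=2\gamma\min\{1/p,1/p'\}$.

\begin{proof}[Proof of (1) for $q<p$]
Let $t=q/p$. By Lemma \ref{lem_res}, there is a non-constant $u\in\D$. Let $r_{k+1}\le r\le r_k$ with $k$ large. Apply H\"older's inequality and PI$(\beta)$ on the balls $B(x_Q,3r_k)$, $Q\in\Q_k$. This gives
\[K_q(u,r)\lesssim\sum_{Q\in\Q_k}m(Q)\Bigl(\frac{r_k^\beta\,\Gamma(u)(B(x_Q,3A_{PI}r_k))}{m(Q)}\Bigr)^t\lesssim r_k^{\beta t}\sum_{Q\in\Q_k}\Gamma(u)(Q)^tm(Q)^{1-t}.\]
In the last step we used that each of these balls meets boundedly many cubes, all of comparable measure. By \eqref{global}, $u\in B^s_q$ for
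\[s=\frac\beta p+\frac{2\gamma t(1-t)}q=\frac\beta p+\frac{2\gamma q}p\Bigl(\frac1q-\frac1p\Bigr)\ge\frac\beta p+\varepsilon\Bigl(\frac1q-\frac1p\Bigr).\qedhere\]
\end{proof}

\begin{proof}[Proof of (1) for $q>p$]
Let $f\in B^s_q$ with $s>\frac\beta p-\varepsilon(\frac1p-\frac1q)$. We show that $f$ is constant. Truncations of $f$ stay in $B^s_q$, so we may assume that $f$ is bounded.

Let $f_k$ be given by Lemma \ref{lem_int} at level $k$, with $a_Q=f_Q$. By Jensen's inequality and VD,
\[\sum_{Q\in\Q_k}m(Q)\,\omega_Q^q\lesssim K_q(f,10r_k)\lesssim r_k^{sq}.\]
Together with martingale convergence, this shows that $f_k\to f$ in $L^q$, and hence in $L^p$.

Let $u=R_1f$. For $v\in\F$ and $\tau\in\mathbb R$ we have
\[\E(u+\tau v)\le\sum_{Q\in\Q_k}\bigl(\Gamma(u)(Q)^{1/p}+|\tau|\,\Gamma(v)(Q)^{1/p}\bigr)^p,\]
with equality at $\tau=0$. So $|\E(u;v)|\le\sum_Q\Gamma(u)(Q)^{1/p'}\Gamma(v)(Q)^{1/p}$. Put $t=q'/p'\in(0,1)$, where $q'=q/(q-1)$. By Lemma \ref{lem_int}, H\"older's inequality and \eqref{global},
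\begin{align*}
|\E(u;f_k)|&\lesssim r_k^{-\beta/p}\sum_Q\Gamma(u)(Q)^{1/p'}m(Q)^{1/p}\,\omega_Q\\
&\le r_k^{-\beta/p}\Bigl(\sum_Qm(Q)\,\omega_Q^q\Bigr)^{1/q}\Bigl(\sum_Q\Gamma(u)(Q)^tm(Q)^{1-t}\Bigr)^{1/q'}\\
&\lesssim r_k^{\,s-\beta/p+2\gamma t(1-t)/q'}.
\end{align*}
Now $2\gamma t(1-t)/q'=\frac{2\gamma q'}{p'}(\frac1p-\frac1q)\ge\varepsilon(\frac1p-\frac1q)$. So the exponent is positive, and $\E(u;f_k)\to0$. Since $\mathcal Lu=|f-u|^{p-2}(f-u)$, we conclude that
\[0=\int f\,\mathcal Lu\dd m=\int(f-u)\,\mathcal Lu\dd m+\E(u;u)=\|f-u\|_p^p+\E(u).\]
Thus $f=u$ and $\E(f)=0$. By PI$(\beta)$ and connectedness, $f$ is constant.
\end{proof}

\begin{proof}[Proof of (2) for $d_{s,p}>p$]
Here $d_h>\beta$. Let $q>\max\{p,\ARC\}$. Choose a metric $d'$ that is quasisymmetric to $d$ and Ahlfors regular of dimension at most $q$. Let $f=d'(x_0,\cdot)$ for some $x_0\in X$.

For $Q\in\Q_k$ with $k$ large, let $\ell_Q$ be the $d'$-distance from $x_Q$ to $X\setminus B(x_Q,r_k/3)$. The $d'$-ball of radius $\ell_Q$ about $x_Q$ lies in $Q$. These balls are disjoint, so $\sum_Q\ell_Q^q\lesssim1$. By quasisymmetry, the oscillation of $f$ on $B(x_Q,3r_k)$ is at most $C\ell_Q$. Hence $K_q(f,r)\lesssim r^{d_h}$, and so $\alpha_q\ge d_h/q$.

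Part (1) remains true if we decrease $\varepsilon$, so we may assume that $\varepsilon<\beta$. It gives $(d_h-\varepsilon)/q\le(\beta-\varepsilon)/p$. Therefore
\[\max\{p,\ARC\}\ge p\,\frac{d_h-\varepsilon}{\beta-\varepsilon}>\frac{pd_h}\beta>p.\qedhere\]
\end{proof}

For the remaining case we use the description of $\ARC$ by combinatorial modulus, due to Carrasco Piaggio \cite{Car13} and to Keith and Kleiner; see also \cite{Kig20,Mur23}. Consider maximal $\rho$-separated sets $W_\rho$, and join two points of $W_\rho$ if their distance is at most $L_0\rho$, where $L_0$ is a fixed large constant. For $q>0$, let $\mathrm{Mod}_q(x,r,\rho)$ be the infimum of $\sum_vw(v)^q$ over all $w:W_\rho\to[0,\infty)$ whose sum along every path from $B(x,r)$ to $X\setminus B(x,2r)$ is at least $1$. We need one direction of their theorem. If $X$ is compact, connected and doubling, and $\mathrm{Mod}_q(x,r,\rho)\to0$ as $\rho/r\to0$ uniformly in $x$ and $r$, then $\ARC\le q$.

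\begin{proof}[Proof of (2) for $d_{s,p}<p$]
Here $d_h<\beta$. By the Morrey--Sobolev inequality \cite[Lemma 5.2]{Yan25}, we have $\F\subseteq C(X)$. Moreover, for $h\in\F$, small $s$ and $d(y,z)\le s$,
\begin{equation}\label{morrey}
|h(y)-h(z)|^p\lesssim s^{\beta-d_h}\,\Gamma(h)(B(y,Cs)).
\end{equation}

Fix $x\in X$ and $r\le\diam(X)$. Let $\phi$ be a cutoff function for $B(x,r)\subseteq B(x,2r)$ with $\E(\phi)\lesssim r^{d_h-\beta}$. Let $u=R_\kappa\phi$ with $\kappa=Kr^{-\beta}$, where $K$ is a large constant. By \eqref{res},
\[\E(u)+\E(u-\phi)\lesssim r^{d_h-\beta},\qquad\|u-\phi\|_p^p\lesssim r^{d_h}/K.\]
If $|u-\phi|>\frac14$ at a point $y$, then \eqref{morrey} gives $|u-\phi|>\frac18$ on $B(y,cr)$, with $c>0$ independent of $K$. This is impossible for large $K$. We fix such a $K$, independently of $x$ and $r$. Then the function
\[g=\min\{1,\max\{0,2u-\tfrac12\}\}\]
equals $1$ on $B(x,r)$ and vanishes outside $B(x,2r)$.

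Choose $n\ge n_0$ with $r_n\asymp r$. By Lemma \ref{lem_res},
\[r^{\beta(p'-1)}\int|\mathcal Lu|^{p'}\dd m=K^{p'-1}\kappa\,\|u-\phi\|_p^p\lesssim r^{d_h-\beta}.\]
So $\Lambda_u(P)\lesssim r^{d_h-\beta}$ for all $P\in\Q_n$.

Let $\rho/r$ be small, and choose $k\ge n$ with $r_k\asymp\rho$. For $v\in W_\rho$, let $w(v)$ be the maximum of $|g(v)-g(v')|$ over the neighbours $v'$ of $v$. This weight is admissible for $\mathrm{Mod}_q(x,r,\rho)$. Let $q=pt$ with $t\in(0,1)$. We use \eqref{morrey}, and then \eqref{key} in the boundedly many cubes of $\Q_n$ that meet $B(x,3r)$:
\begin{align*}
\sum_vw(v)^q&\lesssim\sum_{\substack{Q\in\Q_k\\ Q\cap B(x,3r)\ne\emptyset}}\bigl(\rho^{\beta-d_h}\Gamma(u)(Q)\bigr)^t
\asymp\rho^{\beta t-d_h}\sum_{\substack{Q\in\Q_k\\ Q\cap B(x,3r)\ne\emptyset}}\Gamma(u)(Q)^tm(Q)^{1-t}\\
&\lesssim\Bigl(\frac\rho r\Bigr)^{\beta t-d_h+2\gamma t(1-t)}.
\end{align*}
The exponent is positive at $t=d_h/\beta$, and hence at some $t<d_h/\beta$. For that $t$ we obtain $\ARC\le pt<d_{s,p}$.
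\end{proof}

\section{Proofs of Theorem \ref{thm_grad} and Corollary \ref{cor_time}}\label{sec_diff}

\begin{proof}[Proof of Theorem \ref{thm_grad}]
The metric is geodesic, so we take $A_c=1$. Let $\eta$ be as in Proposition \ref{prop_key}, and choose $\lambda$ with $4\lambda^{2-\beta}\le\eta$. With $N=\lceil\lambda\rceil$ in \eqref{short}, every scale $r\ge\lambda=r_{-1}$ is $(\eta,\lambda)$-short.

Let $t\ge1$ and $R=t^{1/\beta}$. Choose $n\le-1$ with $R<r_n\le\lambda R$. Fix $y\in X$ and put $u=p_t(\cdot,y)$. Then $u\in\D$ and $\mathcal Lu=-\partial_tp_t(\cdot,y)$. The heat kernel upper bound \cite{GHL15} passes to the time derivative by \cite[Theorem 4]{Dav97}, and gives
\[u(x)+t\,|\mathcal Lu(x)|\lesssim\frac1{V(y,R)}\,e^{-c\,d(x,y)/R}.\]
By Lemma \ref{lem_cacc} with $a=0$, every $P\in\Q_n$ therefore satisfies
\[\Lambda_u(P)\lesssim\frac{m(P)}{t\,V(y,R)^2}\,e^{-2c\,d(x_P,y)/R}.\]
Here $\mathrm d\Gamma(u)=|\nabla u|^2\dd m$. By the Cauchy--Schwarz inequality and \eqref{key}, with $k=-1$ and exponent $\frac12$,
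\[\int_P|\nabla u|\dd m\le\sum_{Q\in\Q_{-1},\ Q\subseteq P}\sqrt{\Gamma(u)(Q)m(Q)}\lesssim R^{-\gamma}t^{-1/2}\,\frac{m(P)}{V(y,R)}\,e^{-c\,d(x_P,y)/R}.\]
Summing over $P$ and using VD, we get \eqref{L1} with $\varepsilon=\gamma/\beta$. This bounds $\|\nabla P_t\|_{1\to1}$. Interpolation with $\|\nabla P_t\|_{2\to2}\lesssim t^{-1/2}$ proves the assertion for $q\le2$.

Now let $q\ge2$, with conjugate exponent $q'$. Put $f=\mathbf 1_{B(y,R)}$, $V=V(y,R)$ and $\varphi(s)=\|P_sf\|_2^2$. The heat kernel bounds give
\[\varphi(t)\gtrsim V,\qquad\varphi(Kt)\lesssim\frac{V^2}{V(y,K^{1/\beta}R)}\quad\text{for }K\ge1.\]
As $X$ is connected and unbounded, VD implies reverse doubling. So $\varphi(Kt)\le\varphi(t)/2$ for a fixed large $K$. Since $\varphi$ is convex,
\[2\E(P_tf)=-\varphi'(t)\ge\frac{\varphi(t)-\varphi(Kt)}{Kt}\gtrsim\frac Vt.\]
By H\"older's inequality and the bound already proved for $q'\le2$,
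\[\frac Vt\lesssim\|\nabla P_tf\|_q\,\|\nabla P_tf\|_{q'}\lesssim\|\nabla P_t\|_{q\to q}\;t^{-\frac12-\varepsilon(1-\frac2q)}\,V.\]
This is the required lower bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_time}]
The Revuz measure of $\langle M^{[f]}\rangle$ is a constant multiple of $\Gamma(f)$, which vanishes on $X\setminus S$. Hence $\int_0^\infty\mathbf 1_{X\setminus S}(Y_t)\dd\langle M^{[f]}\rangle_t=0$ almost surely, for quasi-every starting point \cite[Chapter 5]{FOT11}. It remains to bound the dimension.

Under our hypotheses the diffusion is conservative and satisfies \ref{HK}; see \cite{GHL15} and \cite[Theorem 4.5]{KM23}. So there is $K$ such that, for small $\rho$,
\[\mathbb P_z\bigl(d(Y_s,z)<K\rho\bigr)\ge\tfrac12\quad\text{for all }z\in X\text{ and }s\le2\rho^\beta.\]
Fix $\tau\in(0,1)$ and let $t\ge\tau$. By the strong Markov property at the hitting time,
\[\mathbb P_x\bigl(Y\text{ visits }B(y,\rho)\text{ during }[t,t+\rho^\beta]\bigr)\le2\,\mathbb P_x\bigl(Y_{t+2\rho^\beta}\in B(y,(K+1)\rho)\bigr)\le C_\tau\rho^{d_h}.\]

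Let $d_h-\varepsilon<D<d_h$ and $a=1-(d_h-D)/\beta$. Cover $S$ by balls $B(y_i,\rho_i)$ with $\sum_i\rho_i^D$ as small as we wish. For each $i$, cover $[\tau,1/\tau]$ by at most $C_\tau\rho_i^{-\beta}$ intervals of length $\rho_i^\beta$ in $[\tau,\infty)$. Retain those during which $Y$ visits $B(y_i,\rho_i)$. The retained intervals cover $\{t\in[\tau,1/\tau]:Y_t\in S\}$. The expected sum of the $a$-th powers of their lengths is at most
\[C_\tau\sum_i\rho_i^{-\beta+d_h+\beta a}=C_\tau\sum_i\rho_i^D.\]
By Fatou's lemma, this set of times almost surely has zero $a$-dimensional Hausdorff measure. Letting $\tau\downarrow0$ and $D\downarrow d_h-\varepsilon$ completes the proof.
\end{proof}

\end{document}
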